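\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Flt}{\operatorname{Flt}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ini}{\operatorname{in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The maximum width of empty lattice $d$-simplices is $2d-o(d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lattice simplex is \emph{empty} if its vertices are its only lattice points. Iglesias-Vali\~no and Santos proved that empty $4$-simplices have width at most four, and listed the finitely many of width above two. In general dimension $d$, the best bounds on the maximum width were about $1.13\,d$ from below and $O(d\sqrt{\log d})$ from above. We close this gap in two steps:

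- Every convex $d$-body without interior lattice points has a lattice projection, of some dimension $r\ge1$, with normalized volume at most $d^r$. This is sharp. It bounds the width by $8d/\pi$ via Kuperberg's inequality, and by $2d/(d+1)^{1/d}$ via the recently proved symmetric Mahler inequality.

- There are infinitely many empty $d$-simplices of width $2d-O(d^{2/3})$.

In particular, the constant in Khinchine's flatness theorem is linear in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-simplex with vertices in $\Z^d$ is \emph{empty} if it has no further lattice points. A convex body $K\subset\R^d$ is \emph{hollow} if its interior has no lattice points. The \emph{width} of $K$ is the least length of an interval $f(K)$, where $f$ is a nonzero linear functional with integer coefficients. Counting simplices modulo unimodular equivalence, we consider the three numbers
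\[
w_e^\infty(d)\le w_e(d)\le \Flt(d).
\]
Here $w_e(d)$ is the maximum width of an empty $d$-simplex, and $w_e^\infty(d)$ is the largest $w$ such that infinitely many empty $d$-simplices have width at least $w$. The \emph{flatness constant} $\Flt(d)$ is the supremum of the widths of hollow $d$-bodies.

White~\cite{White} showed that $w_e(3)=1$. The next dimension was settled by proving a conjecture of Haase and Ziegler~\cite{HZ}:

\begin{theorem}[Iglesias-Vali\~no and Santos~\cite{IS1}]
\label{thm:IS}
Exactly $179$ empty $4$-simplices have width above two. One has width four and the others have width three.
\end{theorem}

Since width two occurs infinitely often, this gives $w_e^\infty(4)=2$ and $w_e(4)=4$. The same authors later classified all empty $4$-simplices~\cite{IS2}. In general dimension, the best results we know of are these:

\begin{theorem}[\cite{DKNS,LRR,MSW}]
\label{thm:known}
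\
\begin{enumerate}
\item $w_e(d)\ge (1/\ln(1+\sqrt2)-o(1))\,d\approx 1.1346\,d$ \cite{DKNS}. This improves on the constructions in~\cite{Sebo,CS}.
\item There are hollow $d$-simplices, with vertices not required to be in the lattice, of width $2d-O(\sqrt d)$ \cite{MSW}.
\item $\Flt(d)=O(d\sqrt{\log d})$ \cite{LRR}. Earlier bounds include $O(d\log d)$ for simplices~\cite{BLPS} and $O(d\log^3d)$ for all bodies~\cite{RR}.
\end{enumerate}
\end{theorem}

Our main result determines, asymptotically in the dimension, both of the numbers that Theorem~\ref{thm:IS} determines for $d=4$.

\begin{theorem}
\label{thm:main}
We have
\[
2d-O(d^{2/3})\ \le\ w_e^\infty(d)\ \le\ w_e(d)\ \le\ \Flt(d)\ \le\ \frac{2d}{(d+1)^{1/d}},
\]
where the last inequality holds for every $d\ge1$.
\end{theorem}

The last inequality uses the symmetric Mahler inequality, whose proof is in the recent preprint~\cite{Mahler}. If Kuperberg's published bound~\cite{Kup} is used instead, the right-hand side is multiplied by $4/\pi$. So neither the lower bound nor the estimate $\Flt(d)<8d/\pi$ depends on that preprint.

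Doolittle, Katth\"an, Nill and Santos~\cite{DKNS} ask whether $\lim w_e(d)/d$ is finite, whether it equals their constant $1.1346$, and how it compares with $\lim\Flt(d)/d$. By Theorem~\ref{thm:main} both limits equal $2$. The theorem also proves the conjecture $\Flt(d)=\Theta(d)$ of~\cite{BLPS}, and answers the first problem in~\cite{MSW}: no hollow body has width above $2d$.

Table~\ref{table} shows some small cases. We obtain $w_e(5)\in\{4,5,6\}$, and we improve the bound $\Flt(3)<3.972$ of~\cite{ACMS}. We do not classify the wide simplices, and for empty simplices of dimension four Theorem~\ref{thm:IS} remains more precise.

\begin{table}[ht]
\begin{tabular}{l|cccccc}
$d$ & 3&4&5&6&8&10\\ \hline
$w_e(d)\ge$ & 1&4&4&6&8&11\\
$\Flt(d)<$ & 3.78&5.35&6.99&8.68&12.16&15.74
\end{tabular}
\medskip
\caption{Known lower bounds (see~\cite{DKNS}) and the upper bound of Theorem~\ref{thm:main}.}
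\label{table}
\end{table}

A \emph{lattice projection} is a linear map $\pi:\R^d\to\R^r$ with $1\le r\le d$ and $\pi(\Z^d)=\Z^r$. In $\R^r$ we write $\vol$ for Euclidean volume and $\Vol=r!\vol$ for normalized volume. Theorem~\ref{thm:main} rests on a volume bound and a construction:

\begin{itemize}
\item In Section~\ref{sec:volume} we prove the following, and in Section~\ref{sec:width} we turn it into the bound on width.

\begin{theorem}
\label{thm:volume}
Every hollow convex body $K\subset\R^d$ has a lattice projection $\pi:\R^d\to\R^r$ with $\Vol(\pi(K))\le d^r$.
\end{theorem}

This is sharp. The $d$-th dilate of a unimodular simplex is hollow, and each of its $r$-dimensional projections has normalized volume at least $d^r$.

\item In Section~\ref{sec:construction} we prove:

\begin{theorem}
\label{thm:lower}
There is a constant $C$ such that, for every large $d$, infinitely many empty $d$-simplices have width at least $2d-Cd^{2/3}$.
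\end{theorem}
\end{itemize}

The study of hollow bodies through the volumes of their projections goes back to Kannan and Lov\'asz~\cite{KL}. Our proof of Theorem~\ref{thm:volume} takes place on the torus $(\C^*)^d$; lattice width was related to local positivity on toric varieties by Ambro and Ito~\cite{AI}.

The method is adapted from OpenAI's proof of Fujita's freeness conjecture~\cite{Fujita}. Three ideas come from there: minimizing an exponential sum over bases and valuations, varying a minimizer along its center, and applying the Brunn--Minkowski inequality to initial exponents. To reach Theorem~\ref{thm:volume} we bound restrictions to a center by lattice projections, and we obtain the sharp constant from a recursion over successive quotients of spaces of Laurent polynomials. No result of~\cite{Fujita} is assumed.

For Theorem~\ref{thm:lower} we couple many copies of the simplices of~\cite{MSW} in a cycle. This kind of coupling is due to Seb\H{o}~\cite{Sebo} and to Codenotti and Santos~\cite{CS}. The new point is that the building block need not be a lattice simplex.

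\section{Volume of projections of hollow bodies}
\label{sec:volume}

Most of this section is devoted to a discrete form of Theorem~\ref{thm:volume}.

\begin{proposition}
\label{prop:discrete}
Let $S\subset\Z^d$ be a finite set containing $0$, and let $P=\conv(S)+[0,1]^d$. Let $c,q>0$ be real numbers with $c>dq$. Suppose that $r!\,|\pi(S)|\ge c^r$ for every lattice projection $\pi:\R^d\to\R^r$. Then every translate of $\frac1qP$ contains a lattice point.
\end{proposition}

For each $k$ we will define a number $m_k$ as a minimum over valuations. Each minimizer has a \emph{center}, which is a subvariety of the torus. There are two cases:
\begin{itemize}
\item If for some $k$ all these centers are points, an $L^2$ estimate produces the lattice point (Lemma~\ref{lemma:point}).
\item Otherwise $m_0+\dots+m_k$ grows faster than $k^d$ (Lemma~\ref{lemma:growth}). This contradicts a count of the lattice points in $kP$.
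\end{itemize}

\subsection{Tools from complex geometry}

Let $T=(\C^*)^d$, with coordinates $z_1,\dots,z_d$. Put
\[
\omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d},
\qquad \Log z=(\log|z_1|,\dots,\log|z_d|).
\]
We write $\N=\{0,1,\dots\}$, and $h_K$ for the support function of $K$.

A \emph{monomial valuation} $v$ is given by a proper birational morphism $\rho:Y\to T$ with $Y$ smooth, a closed point $y\in Y$, local parameters $x_1,\dots,x_d$ at $y$, and weights $a\in\R_{\ge0}^d$. We regard these data as part of $v$. For $0\ne f\in\mathcal O_{Y,y}$, the value $v(f)$ is the least $\langle a,\gamma\rangle$ over the monomials $x^\gamma$ in the Taylor series of $f$. This extends to a valuation of the field $\C(T)$. Its \emph{log discrepancy} is
\[
A(v):=v(J)\ge0,\qquad\text{where}\quad
\rho^*\omega=J\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.
\]
We allow $a=0$, which gives the trivial valuation.

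Let $s=(s_1,\dots,s_N)$ be nonzero Laurent polynomials. By Hironaka's theorem, $s$ has a \emph{log resolution}. This is a morphism $\rho:Y\to T$ as above, with a simple normal crossing divisor $\sum E_i$ outside of which $\rho$ is an open embedding and no $s_j$ vanishes. Put
\[
n_{ij}=\operatorname{ord}_{E_i}(s_j),\qquad
A_i=1+\operatorname{ord}_{E_i}(\rho^*\omega)\ge1,\qquad
I(y)=\{i:y\in E_i\}.
\]
Given $y\in Y$ and $a\in\R_{\ge0}^{I(y)}$, take local parameters at $y$ that include equations of the $E_i$ through $y$. Give those equations the weights $a_i$, and give the other parameters weight zero. We call the resulting valuation $v_{y,a}$ \emph{adapted} to the resolution. It satisfies
\begin{equation}
\label{eq:linear}
v_{y,a}(s_j)=\sum_i a_in_{ij},\qquad A(v_{y,a})=\sum_i a_iA_i.
\end{equation}
Its \emph{stratum} is the irreducible component $G$ of $\bigcap_{a_i>0}E_i$ through $y$, with $G=Y$ if $a=0$. Its \emph{center} is the closed irreducible subvariety $\rho(G)$ of $T$.

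The next fact is standard (see~\cite{JM}).

\begin{lemma}
\label{lemma:retract}
Fix a log resolution $Y$ of $s$. For every monomial valuation $v$ there is a valuation $v'$ adapted to $Y$ with $A(v')\le A(v)$ and $v'(s_j)=v(s_j)$ for all $j$.
\end{lemma}

\begin{proof}
The valuation $v$ is nonnegative on Laurent polynomials. Since $Y\to T$ is proper, there is a closed point $y\in Y$ with $v\ge0$ on $\mathcal O_{Y,y}$. In particular $v$ vanishes on the units of this ring. Take parameters $y_1,\dots,y_d$ at $y$, numbered so that $y_i$ is an equation of $E_i$ for $i\in I(y)$. Set $a_i=v(y_i)$ for those $i$, and let $v'=v_{y,a}$. Then $v'(s_j)=v(s_j)$.

Let $x_1,\dots,x_d$ and $J$ be the data of $v$. Up to a factor in $\mathcal O_{Y,y}$, the function $J$ equals
\[
\prod_{i\in I(y)}y_i^{A_i}\cdot
\det\Big(\frac{x_l}{y_i}\frac{\partial y_i}{\partial x_l}\Big)_{i,l=1}^d .
\]
The operators $x_l\,\partial/\partial x_l$ do not decrease $v$ on power series, hence neither on their quotients. So every entry of the matrix has $v\ge0$, and $A(v)\ge\sum a_iA_i$.
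\end{proof}

We also use the $L^2$ existence theorem in the following form.

\begin{theorem}[H\"ormander, Demailly; see {\cite[Chapter 5]{Dem}}]
\label{thm:L2}
Let $X$ be a Stein manifold of dimension $d$ with a K\"ahler form $\kappa$, and let $\psi$ be plurisubharmonic with $i\partial\bar\partial\psi\ge\kappa$. Let $\xi$ be a $\bar\partial$-closed $(d,1)$-form with $\int_X|\xi|_\kappa^2e^{-2\psi}dV_\kappa<\infty$. Then $\xi=\bar\partial\zeta$ for a $(d,0)$-form $\zeta$ with $\int_Xe^{-2\psi}|\zeta\wedge\bar\zeta|<\infty$.
\end{theorem}

\subsection{A minimization problem}

Let $S,P,c,q$ be as in Proposition~\ref{prop:discrete}. Fix $\eta>0$ such that
\[
\theta:=\frac{c}{(1+\eta)q}>d.
\]
For $k\ge0$ let $V_k$ be the span of the monomials $z^u$ with $u\in kP\cap\Z^d$, and let $V_{-1}=0$. Then $V_{k-1}\subsetneq V_k$ and $V_{k-1}V_1\subset V_k$.

A \emph{$k$-frame} is a tuple $s=(s_1,\dots,s_N)$ in $V_k$ whose classes form a basis of $V_k/V_{k-1}$. For a $k$-frame $s$ and a monomial valuation $v$, define
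\[
F_k(s,v)=e^{kqA(v)}\Big(\eta+\sum_{j=1}^Ne^{-v(s_j)}\Big),
\qquad m_k=\inf_{s,v}F_k(s,v).
\]
We have $m_0=1+\eta$. The trivial valuation gives $m_k\le\eta+\dim(V_k/V_{k-1})$, so
\begin{equation}
\label{eq:upper}
m_0+\dots+m_k\le(k+1)\eta+\dim V_k=O(k^d).
\end{equation}
We call $(s,v)$ a \emph{minimal pair of level $k$} if $F_k(s,v)=m_k$ and $v$ is adapted to a log resolution of $s$. The center of such a $v$ is a \emph{minimal center}.

\begin{lemma}
\label{lemma:exists}
There is a minimal pair of every level $k\ge1$.
\end{lemma}

\begin{proof}
First fix $s$ and a log resolution of it. By Lemma~\ref{lemma:retract}, the infimum over $v$ can be taken over adapted valuations. By~\eqref{eq:linear}, this amounts to minimizing finitely many continuous functions on orthants $\R_{\ge0}^{I(y)}$. Each is at least $\eta\exp(kq\sum a_i)$, so the infimum is a minimum $m(s)$. It depends only on the collection of arrays $(n_{ij},A_i)_{i\in I(y)}$ for $y\in Y$.

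It remains to show that $m(s)$ takes finitely many values on the variety of frames. By Noetherian induction, it suffices to show that it is constant on a dense open part of each irreducible subvariety $\mathcal B$. We may assume $\mathcal B$ is smooth. Take a log resolution of the universal frame on $T\times\mathcal B$. By generic smoothness we can shrink $\mathcal B$ so that the total space, and every nonempty intersection of components of the divisor, is smooth and surjective over $\mathcal B$. The fibers are then log resolutions of the individual frames, and they all have the same collection of arrays.
\end{proof}

\subsection{All minimal centers are points}

\begin{lemma}
\label{lemma:point}
Suppose that for some $k\ge1$ every minimal center of level $k$ is a point. Then every translate of $\frac1qP$ contains a lattice point.
\end{lemma}

\begin{proof}
Fix a minimal pair $(s,v^*)$ and its resolution $\rho:Y\to T$. All valuations in this proof are adapted to $Y$. Put $s_0=1$, $\eta_0=\eta$ and $\eta_1=\dots=\eta_N=1$. With $\ell_j(v)=kqA(v)-v(s_j)$ we have
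\[
F_k(s,v)=\sum_{j=0}^N\eta_je^{\ell_j(v)}.
\]
For a probability vector $\lambda=(\lambda_0,\dots,\lambda_N)$ let $H(\lambda)=\sum\lambda_j\log(\eta_j/\lambda_j)$. Concavity of the logarithm gives
\begin{equation}
\label{eq:gibbs}
H(\lambda)+\sum_j\lambda_j\ell_j(v)\le\log F_k(s,v),
\end{equation}
with equality when $\lambda_j=\eta_je^{\ell_j(v)}/F_k(s,v)$. The set $W=\{\lambda:H(\lambda)\ge\log m_k\}$ is compact. It is nonempty, by the equality case for the trivial valuation. Define
\[
g(v)=\max_{\lambda\in W}\sum_j\lambda_j\ell_j(v).
\]

\emph{Step 1: the sign of $g$.} By~\eqref{eq:gibbs} we have $g(v^*)\le0$. Also $v^*$ is nontrivial, since its center is a point. We claim that $g(v)>0$ whenever $v$ is nontrivial and its center is not a point.

For such $v$, no multiple $tv$ with $t\ge0$ has a point as center. So $\phi(t):=\log F_k(s,tv)>\log m_k$ for all $t\ge0$. Since $\ell_0(v)>0$, the function $\phi$ attains its minimum on $[0,\infty)$ at some $t_0$, where $\phi'(t_0)\ge0$ and $t_0\phi'(t_0)=0$. Let $\lambda$ give equality in~\eqref{eq:gibbs} for $t_0v$. Then
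\[
\sum_j\lambda_j\ell_j(v)=\phi'(t_0)\ge0,\qquad
H(\lambda)=\phi(t_0)-t_0\phi'(t_0)>\log m_k.
\]
Moving $\lambda$ slightly towards $(1,0,\dots,0)$ keeps it in $W$ and makes the sum strictly positive. This proves the claim.

\emph{Step 2: a weight with finitely many non-integrable points.} Let
\[
\varphi=\frac1{kq}\max_{\lambda\in W}\sum_j\lambda_j\log|s_j|.
\]
This is a convex nondecreasing function of the $\log|s_j|$, so it is plurisubharmonic on $T$. Since all $s_j$ lie in $V_k$,
\begin{equation}
\label{eq:growthphi}
\varphi(z)\le h_{P/q}(\Log z)+O(1).
\end{equation}
Let $\Sigma$ be the set of points of $T$ near which $e^{-2\varphi}$ is not integrable.

Near $y\in Y$, write the equations of the $E_i$, $i\in I(y)$, in polar form with moduli $e^{-a_i}$. By~\eqref{eq:linear}, $\log|s_j|=-v_{y,a}(s_j)+O(1)$. Use as variables the $a_i$, the arguments, and the remaining parameters. In them, $\rho^*|\omega\wedge\bar\omega|$ has density comparable to $e^{-2A(v_{y,a})}$. So the pullback of $e^{-2\varphi}|\omega\wedge\bar\omega|$ has density comparable to
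\[
\exp\Big(-\frac{2}{kq}\,g(v_{y,a})\Big).
\]
The function $a\mapsto g(v_{y,a})$ is continuous and sublinear. If it is positive on $\R_{\ge0}^{I(y)}\setminus\{0\}$, the integral near $y$ converges. If it is nonpositive at some $a\ne0$, it is bounded above on tubes in the direction $a$, and the integral diverges on every neighborhood of $y$.

Since $\rho$ is proper, $\Sigma$ consists of the points $\rho(y)$ such that $g(v_{y,a})\le0$ for some $a\ne0$. By Step 1, $\Sigma$ is nonempty and each of its points is the image of an entire stratum. There are finitely many strata, so $\Sigma$ is finite.

\emph{Step 3: the lattice point.} Fix $b\in\R^d$ and $\varepsilon>0$, and put
\[
\psi=\varphi+\langle b,\Log z\rangle+\varepsilon\sqrt{1+\|\Log z\|^2}.
\]
The second summand is pluriharmonic and the third is the potential of a K\"ahler form. Let $\chi$ be a smooth function on $T$ with compact support, equal to $1$ near $\Sigma$. The form $\bar\partial\chi\wedge\omega$ has compact support disjoint from $\Sigma$. So Theorem~\ref{thm:L2} gives a function $h$ with
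\[
\bar\partial h=\bar\partial\chi,\qquad
\int_T|h|^2e^{-2\psi}|\omega\wedge\bar\omega|<\infty .
\]
Near $\Sigma$ the function $h$ is holomorphic, and convergence of the integral forces $h=0$ on $\Sigma$. Hence $f=\chi-h$ is a nonzero holomorphic function on $T$. Write its Laurent series as $f=\sum_{u\in\Z^d}f_uz^u$.

Let $K_\varepsilon$ be the closed $\varepsilon$-neighborhood of $b+\frac1qP$. By~\eqref{eq:growthphi}, $\psi\le h_{K_\varepsilon}(\Log z)+O(1)$. So both $h$ and $\chi$ are square integrable for the weight $e^{-2h_{K_\varepsilon}(\Log z)}$, and so is $f$. Parseval's identity on the fibers of $\Log$ gives
\[
\sum_u|f_u|^2\int_{\R^d}e^{2\langle u,x\rangle-2h_{K_\varepsilon}(x)}dx<\infty .
\]
If $u\notin K_\varepsilon$, the exponent is positive on an open cone and the integral diverges. Since some $f_u$ is nonzero, $K_\varepsilon$ contains a lattice point. Now let $\varepsilon\to0$.
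\end{proof}

\subsection{Some minimal center is not a point}

We need two counting lemmas. The first is where lattice projections enter.

\begin{lemma}
\label{lemma:restrict}
Let $Z\subset T$ be an irreducible subvariety of dimension $r\ge1$. The functions $z^u|_Z$, $u\in S$, span a space of dimension at least $c^r/r!$.
\end{lemma}

\begin{proof}
We may assume that $z_1,\dots,z_r$ are algebraically independent on $Z$. Taking lexicographically least exponents defines a valuation of $\C(z_1,\dots,z_r)$ with value group $\Z^r$. It extends to a valuation $\nu$ of the finite extension $\C(Z)$, with values in $\Q^r$. The homomorphism $u\mapsto\nu(z^u|_Z)$ maps $\Z^d$ onto a lattice of rank $r$, so in a suitable basis it is a lattice projection $\pi$. Functions with distinct values of $\nu$ are linearly independent over $\C$. Hence the dimension is at least $|\pi(S)|$.
\end{proof}

For $x\in\R_{\ge0}^r$ let $|x|$ denote the sum of its coordinates.

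\begin{lemma}
\label{lemma:moment}
Let $X\subset X'$ and $B\ne\emptyset$ be finite subsets of $\N^r$ with $X+B+\{0,1\}^r\subset X'$. Then
\[
\sum_{\beta\in X'\setminus X}\Big(|\beta|+\frac r2\Big)\ge r\,(r!\,|B|)^{1/r}\,|X|.
\]
\end{lemma}

\begin{proof}
Assume $X\ne\emptyset$. For finite $U\subset\N^r$ put
\[
\widehat U=\{(x,t):x\in U+[0,1]^r,\ 0\le t\le|x|\}\subset\R^{r+1}.
\]
Its volume is $M(U)=\sum_{\beta\in U}(|\beta|+r/2)$. Among subsets of $\R_{\ge0}^r$ of a given volume, the integral of $|x|$ is least for a sublevel set of $|x|$. Therefore
\[
M(U)\ge\tfrac r{r+1}(r!)^{1/r}|U|^{(r+1)/r}.
\]
We have $\widehat X+\widehat B\subset\widehat{X'}$. The Brunn--Minkowski inequality for compact sets gives
\[
M(X')\ge\big(M(X)^{\frac1{r+1}}+M(B)^{\frac1{r+1}}\big)^{r+1}
\ge M(X)+(r+1)M(X)^{\frac r{r+1}}M(B)^{\frac1{r+1}}.
\]
Insert the lower bounds for $M(X)$ and $M(B)$ in the last product.
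\end{proof}

\begin{lemma}
\label{lemma:growth}
If some minimal center of level $k\ge1$ is not a point, then
\[
m_k\ge\frac{\theta}{k+1/(2q)}\,(m_0+\dots+m_{k-1}).
\]
\end{lemma}

\begin{proof}
Let $(s,v)$ be a minimal pair with stratum $G\subset Y$ and center $Z=\rho(G)$ of dimension $r\ge1$. Number the coordinates so that $z_1,\dots,z_r$ are algebraically independent on $Z$.

\emph{Step 1: coordinates.} By~\eqref{eq:linear} we may move the base point $y$ of $v$ to a general point of $G$, and change the parameters of weight zero, without changing $F_k(s,v)$. For general $y$:
\begin{itemize}
\item $y$ lies only on the divisors $E_i$ of positive weight;
\item $Z$ is smooth at $\rho(y)$, with local parameters $t_i=z_i-z_i(\rho(y))$, $1\le i\le r$;
\item $G\to Z$ is a submersion at $y$.
\end{itemize}
So we can use parameters $(x_1,\dots,x_{d-r},t_1,\dots,t_r)$ at $y$, with the equations of those $E_i$ among the $x$'s. Write exponents as $(\alpha,\beta)\in\N^{d-r}\times\N^r$, and the weights of $v$ as $(a,0)$.

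Order the exponents first by $\langle a,\alpha\rangle$, then by $|\beta|$, and then lexicographically. This is a well-order compatible with addition. Let $\ini(f)$ be the least exponent in the series of $f\ne0$, and let $\Gamma_j=\ini(V_j\setminus\{0\})$. Initial exponents add under products, and $|\Gamma_j|=\dim V_j$ by Gaussian elimination. Put
\[
\sigma_j=\sum_{(\alpha,\beta)\in\Gamma_j\setminus\Gamma_{j-1}}e^{-\langle a,\alpha\rangle}.
\]

\emph{Step 2: comparison with the $m_j$.} Choosing one element of $V_j$ for each initial exponent in $\Gamma_j\setminus\Gamma_{j-1}$ gives a $j$-frame. Since $A(v)\ge0$,
\begin{equation}
\label{eq:mj}
m_j\le e^{kqA(v)}(\eta+\sigma_j)\qquad(0\le j<k).
\end{equation}
If $\ini(s_i)$ lies in $\Gamma_{k-1}$, or is the initial exponent of another member of $s$, cancel it by subtracting an element of $V_{k-1}$ or a multiple of that member. The result is again a frame. The exponent $\ini(s_i)$ increases within the finite set $\Gamma_k$, and $v(s_i)$ does not decrease, so $F_k(s,v)$ is still $m_k$. After finitely many steps the initial exponents of $s$ are exactly $\Gamma_k\setminus\Gamma_{k-1}$. Thus
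\begin{equation}
\label{eq:mk}
m_k=F_k(s,v)=e^{kqA(v)}(\eta+\sigma_k).
\end{equation}

\emph{Step 3: variation along $Z$.} Let $v_\varepsilon$ be the monomial valuation with weights $(a,\varepsilon,\dots,\varepsilon)$. Then $A(v_\varepsilon)=A(v)+r\varepsilon$. The possible values of $\langle a,\alpha\rangle$ have no accumulation point. So for small $\varepsilon\ge0$ and every $i$ we have $v_\varepsilon(s_i)=\langle a,\alpha\rangle+\varepsilon|\beta|$, where $(\alpha,\beta)=\ini(s_i)$. By minimality, the right derivative of $F_k(s,v_\varepsilon)$ at $\varepsilon=0$ is nonnegative. That is,
\begin{equation}
\label{eq:variation}
\sum_{\Gamma_k\setminus\Gamma_{k-1}}|\beta|\,e^{-\langle a,\alpha\rangle}\le rkq\,(\eta+\sigma_k).
\end{equation}

\emph{Step 4: growth of the slices.} Let $f$ be in the span of the $z^u$, $u\in S$, with $f|_Z\ne0$. The terms of its series with $\langle a,\alpha\rangle=0$ form the series of $f|_G$. This function is pulled back from $Z$, so its series involves only $t_1,\dots,t_r$. Hence $\ini(f)=(0,\beta)$, where $\beta$ is the initial exponent of $f|_Z$. By Lemma~\ref{lemma:restrict}, the set $B$ of these $\beta$ satisfies $r!\,|B|\ge c^r$.

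The product of such an $f$ with a squarefree monomial in the $t_i$ lies in $V_1$. So $\Gamma_1\supset\{0\}\times(B+\{0,1\}^r)$. For each fixed $\alpha$ we can therefore apply Lemma~\ref{lemma:moment} to
\[
X=\{\beta:(\alpha,\beta)\in\Gamma_{k-1}\},\qquad X'=\{\beta:(\alpha,\beta)\in\Gamma_k\}.
\]
Multiplying by $e^{-\langle a,\alpha\rangle}$ and summing over $\alpha$ gives
\[
\sum_{\Gamma_k\setminus\Gamma_{k-1}}\Big(|\beta|+\frac r2\Big)e^{-\langle a,\alpha\rangle}\ge rc\sum_{j=0}^{k-1}\sigma_j .
\]
Also $\sum_{j<k}\sigma_j\ge k$, because $1,t_1,\dots,t_1^{k-1}\in V_{k-1}$. Together with~\eqref{eq:variation}, these inequalities give
\[
\Big(kq+\frac12\Big)(\eta+\sigma_k)\ge c\sum_{j=0}^{k-1}\sigma_j
\ge\frac c{1+\eta}\sum_{j=0}^{k-1}(\eta+\sigma_j).
\]
Multiply by $e^{kqA(v)}$ and use~\eqref{eq:mj} and~\eqref{eq:mk}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:discrete}]
Suppose some translate of $\frac1qP$ has no lattice point. By Lemma~\ref{lemma:point}, Lemma~\ref{lemma:growth} applies to every $k\ge1$. Then
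\[
m_0+\dots+m_k\ge m_0\prod_{j=1}^k\Big(1+\frac\theta{j+1/(2q)}\Big)=\Omega(k^\theta).
\]
Since $\theta>d$, this contradicts~\eqref{eq:upper}.
\end{proof}

\subsection{From lattice points to volumes}

To apply Proposition~\ref{prop:discrete} we must count lattice points uniformly over all projections.

\begin{lemma}
\label{lemma:uniform}
Let $K\subset\R^d$ be a convex body with $0$ in its interior, and let $S_n=nK\cap\Z^d$. Suppose that $\Vol(\pi(K))>d^r$ for every lattice projection $\pi:\R^d\to\R^r$. Then there are $c_0>d$ and $n_0$ such that $r!\,|\pi(S_n)|\ge(c_0n)^r$ for all $n\ge n_0$ and all $\pi$.
\end{lemma}

\begin{proof}
Choose $0<\delta<1$ with $[0,2\delta]^d\subset K$, and an integer $M\ge((d+1)/\delta)^d$. There are two kinds of projections.

Suppose first that some $r\times r$ minor of $\pi$, say the first one, has absolute value at least $M$. Then $L=\pi(\Z^r\times\{0\})$ has finite index at least $M$ in $\Z^r$. The images of the boxes $\{0,\dots,j\}^d$ in $\Z^r/L$ grow strictly with $j$ until they fill this group. So $\pi(\{0,\dots,M\}^d)$ meets at least $M$ cosets of $L$. For $n\ge M/\delta$, the set $S_n$ contains
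\[
\{0,\dots,M\}^d+\big(\{0,\dots,\lfloor\delta n\rfloor\}^r\times\{0\}\big).
\]
Hence $|\pi(S_n)|\ge M(\delta n)^r\ge((d+1)n)^r$.

The maximal minors determine the kernel, so modulo $GL_r(\Z)$ only finitely many projections remain. Fix one of them. There is an $R$ such that every point of a fiber $\pi^{-1}(u)$, $u\in\Z^r$, is within distance $R$ of a lattice point of that fiber. So for each $0<\tau<1$ and all large $n$ we have $\pi(S_n)\supset\tau n\,\pi(K)\cap\Z^r$. Therefore
\[
\liminf_{n\to\infty} r!\,|\pi(S_n)|/n^r\ge\Vol(\pi(K))>d^r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Suppose that $\Vol(\pi(K))>d^r$ for all $\pi$. We show that no translate of $K$ is hollow, so we may assume that $0$ is interior to $K$. Take $c_0$ from Lemma~\ref{lemma:uniform} and fix $1<\tau<c_0/d$. For large $n$, Proposition~\ref{prop:discrete} applies with $S=S_n$, $c=c_0n$ and $q=\tau n$. Moreover $\frac1qP\subset\frac1\tau K+[0,1/q]^d$, which lies in the interior of $K$ for large $n$.
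\end{proof}

\section{Maximum width of hollow bodies}
\label{sec:width}

We write $C^\circ$ for the polar of a body $C=-C\subset\R^n$. The inequality
\begin{equation}
\label{eq:mahler}
\vol(C)\vol(C^\circ)\ge\gamma^{\,n-1}\,\frac{4^n}{n!}
\end{equation}
holds for all such convex bodies with $\gamma=\pi/4$ by~\cite{Kup}, and with $\gamma=1$ by~\cite{Mahler}.

For $\gamma=1$ the next lemma is Makai's conjecture, which Lian and Xue~\cite{LX} deduced from the symmetric Mahler inequality. We recall the argument in order to keep track of $\gamma$.

\begin{lemma}
\label{lemma:makai}
A convex body $Q\subset\R^r$ of width at least $w$ has $\Vol(Q)\ge(r+1)(\gamma w/2)^r$.
\end{lemma}

\begin{proof}
Let $D$ be the unit ball of the norm $\|f\|=\max_Qf-\min_Qf$ on linear functionals. Minkowski's first theorem gives $\vol(D)\le(2/w)^r$.

Let $C$ be the convex hull of $Q\times\{1\}$ and $(-Q)\times\{-1\}$. Rogers and Shephard~\cite{RS} proved that $\vol(C)\le\frac{2^{r+1}}{r+1}\vol(Q)$. The fiber of $C^\circ=\{(f,t):|f+t|\le1\text{ on }Q\}$ over $f$ has length $\max\{2-\|f\|,0\}$. So $\vol(C^\circ)=\frac{2^{r+1}}{r+1}\vol(D)$. Now~\eqref{eq:mahler} with $n=r+1$ gives $r!\vol(Q)\vol(D)\ge(r+1)\gamma^r$.
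\end{proof}

\begin{theorem}
\label{thm:flat}
For every $d\ge1$ we have $\Flt(d)\le\dfrac{2d}{\gamma\,(d+1)^{1/d}}$.
\end{theorem}

\begin{proof}
Let $K$ be hollow of width $w$, and take $\pi$ from Theorem~\ref{thm:volume}. Nonzero integer functionals pull back under $\pi$, so $\pi(K)$ has width at least $w$. Lemma~\ref{lemma:makai} gives $(r+1)(\gamma w/2)^r\le d^r$. Finally, $(r+1)^{1/r}\ge(d+1)^{1/d}$ for $1\le r\le d$.
\end{proof}

The case $\gamma=1$ is the upper bound in Theorem~\ref{thm:main}. The case $\gamma=\pi/4$ gives $\Flt(d)<8d/\pi<3d$, which is all that the next section uses.

\section{Construction of wide empty simplices}
\label{sec:construction}

We first build a wide simplex whose only lattice point is one of its vertices. We then couple many copies of it into an empty lattice simplex.

\begin{lemma}
\label{lemma:block}
For every large $n$ there is an $n$-simplex $K=\conv(0,u_1,\dots,u_n)$ of width at least $2n-O(\sqrt n)$ with $K\cap\Z^n=\{0\}$.
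\end{lemma}

\begin{proof}
Take the hollow $(n-1)$-simplex of Theorem~\ref{thm:known}(2) and shrink it slightly towards an interior point. This gives a simplex $\Delta$ with no lattice points, of width $w\ge2n-O(\sqrt n)$.

Choose $p\in\Z^{n-1}$ so that $\conv(\Delta\cup\{p\})$ has as few lattice points as possible. Then $p$ is its only lattice point. Indeed, $p$ is an extreme point, so replacing it by another lattice point of this polytope would lower the count. Translate so that $p=0$, and let $K$ be the convex hull of the origin and $\Delta\times\{2n\}$.

A lattice point $\lambda(x,2n)$ of $K$, with $x\in\Delta$, has $\lambda x=0$. Since $x\ne0$, it is the origin. A nonzero integer functional is either nonconstant on $\Delta\times\{2n\}$ or a multiple of the last coordinate. So $K$ has width at least $\min\{w,2n\}$.
\end{proof}

\begin{lemma}
\label{lemma:cycle}
Let $K=\conv(0,u_1,\dots,u_n)$ be an $n$-simplex of width $w\ge3n/2$ with $K\cap\Z^n=\{0\}$. For every integer $N\ge15$ there is an empty $nN$-simplex of width at least $(N-14)w$.
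\end{lemma}

\begin{proof}
By Theorem~\ref{thm:flat}, every translate of $2K$ has an interior lattice point. Put $m=N-7$ and choose lattice points
\[
a_j\in mu_j+2K\subset(m+2)K,\qquad j=1,\dots,n.
\]
They are nonzero, since the cone over $K$ is pointed.

The lattice points of $5K$ span $\R^n$. Indeed, given a real linear functional $f\ne0$, let $x\in K$ maximize $|f|$. Then $f$ does not vanish anywhere on $3x+2K\subset5K$. Choose linearly independent lattice points $b_1,\dots,b_n\in5K$ with determinant of least absolute value. The simplex $\conv(0,b_1,\dots,b_n)$ is empty, since a further lattice point in it could replace some $b_j$ and lower the determinant.

Split $\R^{nN}$ into $N$ blocks of size $n$, indexed by $i\in\Z/N\Z$. Let $p_{ij}$ have $a_j$ in block $i$, $b_j$ in block $i+1$, and zeros elsewhere. Let $\Delta$ be the convex hull of the origin and the $nN$ points $p_{ij}$.

\emph{Lattice points.} Let $x=\sum\lambda_{ij}p_{ij}$ be a nonzero lattice point, with $\lambda_{ij}\ge0$ and $\sum\lambda_{ij}\le1$. Put $\lambda_i=\sum_j\lambda_{ij}$. The $i$-th block of $x$ is
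\[
x_i=\sum_j\lambda_{ij}a_j+\sum_j\lambda_{i-1,j}b_j\ \in\ \big((m+2)\lambda_i+5\lambda_{i-1}\big)K.
\]
These $N$ dilation factors add up to at most $m+7=N$. So some $x_i$ lies in $K$, and is therefore zero. As the cone over $K$ is pointed, the corresponding $\lambda_i$ is zero.

Not all $\lambda_i$ vanish, so there is an index $i$ with $\lambda_{i-1}>0=\lambda_i$. For this index, $x_i=\sum_j\lambda_{i-1,j}b_j$ is a nonzero lattice point of $\conv(0,b_1,\dots,b_n)$. Hence some $\lambda_{i-1,j}$ equals $1$, and $x=p_{i-1,j}$.

\emph{Width.} Let $f=(f_i)_i$ be a nonzero integer functional, and let $w_i$ be the length of $f_i(K)$. Choose $i$ with $w_i$ largest, so that $w_i\ge w$. Put $u_0=a_0=b_0=0$ and $p_{i0}=0$. Take $j,j'\in\{0,\dots,n\}$ with $f_i(u_j-u_{j'})=w_i$. Then
\begin{align*}
f(p_{ij}-p_{ij'})&=f_i(a_j-a_{j'})+f_{i+1}(b_j-b_{j'})\\
&\ge(m-2)w_i-5w_{i+1}\ge(N-14)w.
\end{align*}
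In particular the lattice polytope $\Delta$ has positive width, so it is full-dimensional. Being the convex hull of $nN+1$ points, it is a simplex.
\end{proof}

To reach every dimension we use the following fact from~\cite[proof of Theorem~1.2(1)]{DKNS}. If $\Delta$ is an empty simplex of dimension at least two and width $w$, there is a lattice point $p$ such that, for every integer $h\ge w$, the convex hull of $\Delta\times\{0\}$ and $(p,h)$ is an empty simplex of width at least $w$. Different values of $h$ give different volumes.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For large $d$ let $n=\lceil d^{2/3}\rceil$ and $N=\lfloor(d-1)/n\rfloor$, so that $d-n\le nN\le d-1$. Lemmas~\ref{lemma:block} and~\ref{lemma:cycle} give an empty $nN$-simplex of width at least
\[
(N-14)\big(2n-O(\sqrt n)\big)=2d-O(n)-O(d/\sqrt n)=2d-O(d^{2/3}).
\]
Raise its dimension to $d$ one step at a time, as above. The last step yields infinitely many inequivalent simplices.
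\end{proof}

Theorems~\ref{thm:lower} and~\ref{thm:flat} together prove Theorem~\ref{thm:main}.

\end{document}
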